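\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\newtheorem{corox}[thmx]{Corollary}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathbb X}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\kk}{\mathfrak k}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Conformal flows on closed Lorentz manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed smooth Lorentz manifold of dimension at least four is conformally flat as soon as it carries a conformal flow which preserves no absolutely continuous probability measure. No assumption of analyticity, homogeneity or topology is made.
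\end{abstract}

\maketitle

\section{Introduction}

A group of conformal transformations is \emph{essential} if it preserves no metric in the conformal class. Ferrand and Obata \cite{Fe,Ob} proved that the round sphere is the only closed Riemannian manifold with an essential conformal group. In Lorentz signature there are many closed essential examples \cite{F1}, and all the known smooth ones are conformally flat. The \emph{Lorentzian Lichnerowicz conjecture}, which goes back to D'Ambra and Gromov \cite{DG}, predicts that this always happens.

For isometries, the theory starts from an invariant finite volume. This is how Frances classifies the closed Lorentz $3$-manifolds with noncompact isometry group \cite{F4}: Poincar\'e recurrence produces local Killing fields, and these determine the geometry. A conformal flow comes with no invariant volume, and this is the first obstacle to the conjecture.

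Most progress so far concerns real analytic metrics, for which flatness has to be established on one open set only. The conjecture is then known for finite fundamental group \cite{MP}, and for the identity component in dimension three \cite{FM}. For a single flow in arbitrary dimension, the closest result to ours is the following.

\begin{theorem}[\cite{DFMPZ}]
Let $X$ be a conformal vector field on a closed real analytic Lorentz manifold. Either every point has a neighborhood on which $X$ preserves a metric of the conformal class, or the manifold is conformally flat.
\end{theorem}

Results for smooth metrics have required large groups, such as $\operatorname{SL}(2,\R)$ in \cite{P1}, or local homogeneity (see \cite{LMZ}, and the work of Mehidi described in \cite{DFMPZ}). The purpose of this paper is to treat a single flow, for smooth metrics and in every dimension $n\geq4$, when invariant volumes are absent.

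\subsection{Statement of results}

Throughout, $(M,g)$ is a closed connected $C^\infty$ Lorentz manifold of dimension $n\geq 4$, with Weyl tensor $W$. We let $X$ be a conformal vector field, with flow $\varphi^t$, and we write $(\varphi^t)^*g=\lambda_t^2g$ with $\lambda_t>0$.

\subsubsection{A flatness theorem}

\begin{thmx}\label{A}
If the flow of $X$ preserves no absolutely continuous probability measure, then $(M,g)$ is conformally flat.
\end{thmx}

This fails in every signature $(p,q)$ with $p,q\geq2$: the counterexamples to the pseudo-Riemannian conjecture found by Frances \cite{F3} satisfy the hypothesis. Theorem~\ref{A} says that their mechanism cannot occur in Lorentz signature. It follows from a more precise statement.

\begin{thmx}\label{B}
If $(M,g)$ is not conformally flat, there are a nonempty open set $U\subset\{W\neq0\}$ and a constant $c>0$ such that $\lambda_t\geq c$ on $U$ for all $t\in\R$.
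\end{thmx}

This is easy when some scalar polynomial invariant of $W$ is nonzero. The content of the theorem lies in the case where $W$ is nilpotent, as it is for gravitational waves, and may vanish to infinite order on an arbitrary closed set.

\begin{corox}\label{C}
If the wandering points of a conformal flow are dense in $M$, then $(M,g)$ is conformally flat. If $\pi_1(M)$ is finite, every conformal flow preserves an absolutely continuous probability measure.
\end{corox}

\subsubsection{Manifolds which are not conformally flat}

Theorem~\ref{B} makes the recurrence argument of \cite[Proposition 3.3]{F4} available for conformal flows.

\begin{corox}\label{D}
Assume that $(M,g)$ is not conformally flat and that $\Conf^o(M,g)$ is noncompact. Then on some nonempty open set, $W_x$ is nonzero and has a noncompact stabilizer in $\OO(T_xM)$. In dimension four, the Petrov type is $D$ or $N$ on this set.
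\end{corox}

\subsubsection{What is not proved}

These results fall short of the full conjecture. They concern flows and not discrete groups. They also leave open the case of an essential flow which preserves an absolutely continuous probability measure. In particular, the hypothesis of Theorem~\ref{A} is more restrictive than strong essentiality in the sense of \cite{F3}.

\subsection{Strategy and organization}

Put $\Omega=\{W\neq0\}$, and call $x$ \emph{collapsing} if $\inf_t\lambda_t(x)=0$. After some examples in Section~\ref{s2}, we assume
\begin{equation}\tag{H}
\Omega\neq\emptyset,\ \text{and collapsing points are dense in }\Omega,
\end{equation}
and we work towards a contradiction.

In Section~\ref{s3}, collapse produces a family of lightlike hypersurfaces. The method is the approximate stability of Zeghib \cite{Ze}, whose conformal versions are developed in \cite{F2,MP}. Curvature then bounds from below the rate at which these leaves separate.

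There are four possible behaviors of $X$ with respect to the leaves. Three of them are excluded in Sections~\ref{s4} and~\ref{s5}. The main observation is that the function $s=g(X,X)$ is bounded, which forces the leaves to be complete. In the last case, Section~\ref{s6} constructs a parallel lightlike vector field. It uses Gromov's integrability theorem and a Heisenberg commutator, in the spirit of \cite{F4}.

This field yields a linear differential inequality for $s$, valid on all of $M$. In Section~\ref{s7}, the inequality plays the role of analyticity and gives the contradiction. The results above are deduced in Section~\ref{s8}.

\section{Some examples}\label{s2}

\subsection{Collapsing flows}
The flow $(u,x,v)\mapsto(u,e^{-t}x,e^{-2t}v)$ is conformal for the flat metric $2du\,dv+|dx|^2$. It descends to the Hopf manifold $(\R^n\setminus\{0\})/\langle 2\,\mathrm{Id}\rangle$, where all points with $u\neq0$ are collapsing. It is also conformal for every plane wave $2du\,dv+Q(x)du^2+|dx|^2$, with $Q$ a quadratic form. So compactness cannot be dropped from Theorem~\ref{A}.

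The manifolds of \cite{F3} are Hopf quotients of a nonflat wave of higher signature. They carry a flow for which almost every orbit converges to the quotient of a coordinate axis.

\subsection{Isometric flows}
Take the product of a flat Lorentz hyperbolic torus bundle \cite[Section 2.2]{F4} with a generic closed Riemannian manifold of dimension at least two. The suspension flow is isometric and is not relatively compact, while $W\not\equiv0$. So Corollary~\ref{D} is not vacuous.

\section{Collapse, curvature, and lightlike leaves}\label{s3}

Lengths $|\cdot|$ refer to fixed auxiliary Euclidean metrics on the bundles involved. We write $\alpha\lesssim\beta$ for $\alpha\leq C\beta$, and $\alpha\asymp\beta$ for a two-sided bound. The constants may depend on local data fixed beforehand. They never depend on the time $t$ or on the position along a leaf.

\subsection{The tractor connection}

We recall the facts we need from \cite{BEG,CS}. The tractor bundle $\cT$ has a scalar product of signature $(2,n)$ and a metric connection, both conformally invariant. A metric of the conformal class splits it as $\R\oplus TM\oplus\R$, with quadratic form $2\alpha\beta+g(\xi,\xi)$ and
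\begin{equation}\label{conn}
\nabla_v(\alpha,\xi,\beta)=\big(v\alpha-g(\xi,v),\ \nabla_v\xi+\beta v+\alpha\mathsf Pv,\ v\beta-\mathsf P(v,\xi)\big).
\end{equation}
Here $\mathsf P$ is the Schouten tensor. The curvature is
\[
K(v,w)(\alpha,\xi,\beta)=\big(0,\ W(v,w)\xi+\alpha C(v,w),\ -g(C(v,w),\xi)\big),
\]
where $C$ is the Cotton tensor. The tensor $C$ is trace-free and its cyclic sum vanishes.

Let $T=(0,0,1)$ in the splitting of $g$. The flow acts on $\cT$, and $\varphi^t_*T=\lambda_t^{-1}T$. The field $X$ corresponds to a flow-invariant section $\X$ of $\mathfrak{so}(\cT)$, characterized by $\mathcal L_X=\nabla_X-\X$. It satisfies
\begin{equation}\label{kill}
\X T=(0,X,*),\qquad \nabla_v\X=K(v,X).
\end{equation}

The group $\Conf(M,g)$ acts properly on tractor frames, that is, on $2$-jets \cite{Ko}. We also need one consequence of the formula for the change of Levi-Civita connection. Let $\nu$ be lightlike and $e,e'\perp\nu$. Under a rescaling $e^{2\omega}g$ with $\omega(x)=0$,
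\begin{equation}\label{tidal}
(\nabla_\nu W)_x(e,\nu,\nu,e')\quad\text{changes by}\quad-4\,d\omega(\nu)\,W_x(e,\nu,\nu,e').
\end{equation}

\subsection{The flag bundle}

Let $\F$ be the compact manifold of flags $\zeta=(x,D,P)$, where $P\subset\cT_x$ is a totally isotropic plane containing $T$, and $D\subset P$ is a line. The plane $P$ amounts to a lightlike line $\ell\subset T_xM$. Parallel transport develops a curve of $\F$ into a curve of triples $(\R T,D,P)$ in a fixed vector space. The curve is determined by its origin and its development, and depends continuously on them.

The curves along which $D$ is parallel define a distribution $\cH$ of rank $n-1$. Those along which $D$ and $P$ are both parallel define a line field $\cN\subset\cH$. Its integral curves, which we call \emph{lines}, project to lightlike geodesics.

The \emph{vertices} are the flags with $D=\R T$. They form a compact hypersurface $\cV$ transverse to $\cN$. Hence a line which misses $\cV$ stays at a definite distance from it. Outside $\cV$, the distribution $\cH$ projects isomorphically onto $\ell^\perp$. At a vertex, $\cH\cap T\cV$ projects to zero.

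The space $E=D^\perp/D$ is Lorentzian. Let $\Sp\simeq S^{n-2}$ be its sphere of lightlike lines. Then $P/D\in\Sp$, and $\cH/\cN$ is the tangent space of $\Sp$ at this point.

A flag is \emph{aligned} if, for all $v,w\in\cH$, $l\in\cN$ and $y\in T_xM$,
\begin{equation}\label{al}
\begin{gathered}
K(v,w)\in D\wedge D^\perp,\qquad K(v,y)D\subset D,\\
K(l,v)=0,\qquad K(l,y)\in D\wedge D^\perp.
\end{gathered}
\end{equation}
This is a closed condition. Outside $\cV$, choose a metric in which $D=(0,\ell,0)$, and a null frame $(l,e_i,\nu)$ with $l\in\ell$. The \emph{weight} of a component of a tensor is its number of $l$'s minus its number of $\nu$'s. Then \eqref{al} says that all components of $W$ and $C$ of weight $\geq0$ vanish. If $W_x\neq0$, at most one line $\ell$ has this property.

A \emph{leaf} is a maximal connected integral manifold of $\cH$ in $\F\setminus\cV$ which consists of aligned flags. It projects to an immersed lightlike hypersurface of $M$. By \eqref{al}, the bundles $D$ and $E$ are flat along a leaf $L$. So $P/D$ defines a submersion $\delta:\tilde L\to\Sp$ which is constant on lines.

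\subsection{Leaves produced by collapse}

\begin{proposition}\label{leaves}
Every neighborhood of a collapsing point meets a leaf $L$ with the following property. There are times $t_k$ such that, for every $z\in\tilde L$ outside one fiber of $\delta$, we can find points $z_k\to z$ in $M$ and hyperplanes $H_k\to T_zL$ with
\[
\|D_{z_k}\varphi^{t_k}|_{H_k}\|\lesssim\lambda_{t_k}(z_k)\to0 .
\]
\end{proposition}

\begin{proof}
Let $\epsilon_k=\lambda_{t_k}(x)\to0$, and let $p_k$ be the action of $\varphi^{t_k}$ on $\cT_x$. By the Cartan decomposition of $\OO(2,n)$, there is a totally isotropic plane $\Delta_k$ such that $p_k$ is uniformly bounded on $\Delta_k^\perp$. Since $|p_kT|\to\infty$, we have $T\notin\Delta_k^\perp$. So $D_k=\Delta_k\cap T^\perp$ is a line, and $D_k^\perp=\R T\oplus\Delta_k^\perp$.

\emph{Curves with short image.} Consider a curve from $x$ whose development consists of unit isotropic vectors $T(r)\in D_k^\perp$. Write $T(r)=\rho(r)N_k+\eta(r)$, where $\eta\in\Delta_k^\perp$ and $N_k$ is a fixed unit vector. Suppose that $\rho(r)\gtrsim\rho(0)$. Then $|p_kT(r)|\asymp\rho(r)/(\rho(0)\epsilon_k)$.

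As long as the image of the curve under $\varphi^{t_k}$ has length at most $1$, parallel transport along this image is bounded. Its speed is then comparable to
\[
\frac{|p_kT\wedge p_kT'|}{|p_kT|^2}\lesssim\epsilon_k\,\rho(0)\Big(\frac{|\eta'|}{\rho}+\frac{|\rho'|}{\rho^2}\Big).
\]
So the image has length $O(\epsilon_k)$, provided the development has bounded length and is made of a piece where $\rho$ increases followed by a piece where $\rho\gtrsim1$.

The isotropic cone of $D_k^\perp$ has coordinates $(\vartheta,\omega)\in S^1\times S^{n-2}$ in which $\rho$ is proportional to $|\sin\vartheta|(1-\omega\cdot\omega_0)$. Move $\omega$ away from $\omega_0$, and then $\vartheta$ away from $\pi\mathbb Z$, by a fixed small amount. This gives a short initial piece along which $\rho$ increases and at the end of which $\rho\gtrsim1$. Along a subsequence, the endpoints and the transported $D_k\subset\Delta_k$ converge. We get a flag $\zeta\notin\cV$, over a point close to $x$, and a plane $\Delta\supset D$ with $T\notin\Delta^\perp$.

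Let $\gamma$ be an $\cH$-path from $\zeta$ whose development avoids $\Delta$. It is a limit of curves as above, whose images have length tending to $0$. At their endpoints $z_k$, the map $\varphi^{t_k}_*$ therefore differs from $p_k$ by bounded transports. Hence $\lambda=\lambda_{t_k}(z_k)\to0$. Moreover $D\varphi^{t_k}$ is $O(\lambda)$ on the hyperplane $H_k$ defined by $\Delta_k^\perp\cap T^\perp$.

\emph{Curvature.} By the Cartan decomposition of $\OO(1,n-1)$, there are null frames at $z_k$, converging to a frame $(l,e_i,\nu)$ with $l\in\ell$, whose images have lengths comparable to $\lambda e^{-\chi},\lambda,\lambda e^{\chi}$ for some $\chi\geq0$. A component of $W$ of weight $m\geq0$ is thus $O(\lambda^2e^{-m\chi})$, and vanishes in the limit.

In the same way, $\ip{K(v,w)\xi}{\eta}=0$ at the end of $\gamma$ for $\xi,\eta\in\Delta^\perp$, when $(v,w)$ is $(e_i,e_j)$, $(l,e_i)$ or $(l,\nu)$. Use a metric in which $(1,0,0)\in\Delta$. Then $C(v,w)\in\ell$ for these pairs. The only other components of weight $\geq0$ are $C(e,l,\nu)$ and $C(e,\nu,l)$. They are opposite by the trace identity and equal by the cyclic identity. So $\gamma$ ends at an aligned flag.

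\emph{Integrability.} Since $\dim\Sp\geq2$, every $\cH$-path from $\zeta$ in $\F\setminus\cV$ is a limit of paths $\gamma$ as above. So the orbit of $\zeta$ under $\cH$ in $\F\setminus\cV$ consists of aligned flags. This orbit is an immersed submanifold \cite{Su}. On it $\cH$ is involutive, by \eqref{al}. So the orbit is a leaf.
\end{proof}

\subsection{Patches and sheets}

From now on we assume (H). A \emph{patch} is an open set $V\subset\Omega$ with a smooth section $V\to\F$ whose image is foliated by pieces of leaves. These pieces, or \emph{plaques}, are the level sets of a coordinate $u\in J$.

\emph{Every nonempty open subset of $\Omega$ contains a patch.} Indeed, by Proposition~\ref{leaves} and continuity, $W$ determines a line $\ell$ at each point of $\Omega$. This line is a semi-algebraic function of $W$, so it is smooth on a dense open set. Along a leaf, $D=\R(0,l,\beta)$ with $\nabla_el\equiv-\beta e$ modulo $\ell$, by \eqref{conn}. So $\ell$ determines a smooth section of $\F$ which contains the plaques given by Proposition~\ref{leaves}. These are dense. Finally, lying on a leaf is a closed condition in $\F\setminus\cV$.

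We shall shrink patches freely. Since the section is canonical, the lift of $X$ to $\F$ is tangent to it.

A \emph{sheet} is a smooth family of pieces of leaves, parametrized by $u$. Any path in a leaf which starts in a patch can be copied on the neighboring leaves, so its endpoint lies in a sheet. On a sheet, choose a nonzero section $I$ of $D$ which is parallel along the leaves, and let $I'$ be the class of $\nabla_{\partial_u}I$ in $E$. It does not depend on the choice of $\partial_u$, and by \eqref{al} it is parallel along the leaves.

The function $\ip{I'}{T}$ measures the normal displacement of the leaves. A point is \emph{regular} if it does not vanish there, that is, if the sheet maps to $M$ by a local diffeomorphism. We put
\[
a=|\ip{I'}{T}|/|I|.
\]
At regular points away from $\cV$ we have $a\asymp1/|du|$. Thus $a$ measures the derivative of the holonomy of the leaves.

Choose also a section $T_*$ of the light cone of $E$ over part of $\Sp$. It defines a Riemannian metric there. Let $\sigma>0$ be given by $T=\sigma T_*$ in $E$. A unit vector for this metric corresponds to a vector of length $\asymp\sigma$ in $\ell^\perp/\ell$. If all these data are pushed by $\varphi^t$, then $\sigma$ is multiplied by $\lambda_t$.

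\subsection{Curvature along lines}

For $v\in\cH/\cN$, let $\bar K(v)$ be the class of $K(\partial_u,v)$ modulo $D\wedge D^\perp$. We define three tensors.
\begin{itemize}
\item $\Psi_1(v)$ is the endomorphism of $P^\perp/P$ induced by $\bar K(v)$.
\item If $\Psi_1\equiv0$, the trace identity for $W$ gives $\bar K(v)=T_*\wedge\Psi_2(v)$, with $\Psi_2(v)\in P^\perp/P$.
\item If also $\Psi_2\equiv0$, the trace and cyclic identities give $K(\cN,\cdot)=0$ and $K(\cH,\cH)=0$. Then $K(\partial_u,v)=I\wedge w$, and $\Psi_0(v)$ is the class of $w$ in $P^\perp/P$.
\end{itemize}
In the last case, let $\Theta$ be the operator $W(\cdot,\partial_u)\partial_u$ on $\ell^\perp/\ell$. It equals $\pm\ip{I'}{T_*}\Psi_0$, and $|W|\asymp|\Theta||du|^2$.

\begin{lemma}\label{tube}
Let $z$ be a regular point of a sheet. Let $\Psi_j$ be the first of $\Psi_1,\Psi_2,\Psi_0$ which does not vanish identically near $z$, and assume that $\Psi_j(z)\neq0$. Then $\Psi_j$ is parallel along lines. The \emph{tube} formed by the full lines passing close to $z$ misses $\cV$. On this tube and on all its images by the flow,
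\begin{equation}\label{lower}
a\sigma^j\gtrsim1 .
\end{equation}
\end{lemma}

\begin{proof}
Follow the lines up to their first vertex, if there is one. Let $l$ be a vector field tangent to them. By \eqref{al}, $\iota_lK=du\otimes\eta$ with $\eta\in D\wedge D^\perp$. The Bianchi identity gives $\mathcal L_lK=-du\wedge\nabla\eta$. So $\bar K$ is invariant along lines. If $\bar K\equiv0$, then $\eta=0$ and $K$ itself is invariant.

At a vertex, each class $v\in\cH/\cN$ has a representative which projects to zero in $M$. This would force $\Psi_j=0$. So the lines miss $\cV$, and stay at a definite distance from it.

Modulo $\cH$, the vector $\partial_u$ has length $\asymp a$. Since $K$ is bounded, $\bar K(v)$ is $O(a\sigma)$ for unit $v$. When $j=0$, the same bound holds for $K(\partial_u,v)$. Now $|T_*|\asymp1/\sigma$ and $|I|\asymp\sigma/a$. Hence
\begin{equation}\label{psi}
|\Psi_1|\lesssim a\sigma,\qquad|\Psi_2|\lesssim a\sigma^2,\qquad|\Psi_0|\lesssim a^2 .
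\end{equation}
The left-hand sides are constant along lines and are preserved by the flow.
\end{proof}

\subsection{Four types of patches}

The function $du(X)$ depends only on $u$. After shrinking a patch, either it never vanishes, and we call the patch \emph{transverse}, or it vanishes identically.

In the second case the flow preserves each leaf meeting the patch, and $\X I=\kappa(u)I$. The endomorphism $A$ of $E$ induced by $\X$ is parallel along leaves, by \eqref{kill} and \eqref{al}. Differentiating $\X I=\kappa I$ in $u$ gives
\begin{equation}\label{eigen}
AI'=\kappa I' .
\end{equation}
Moreover $s=\ip{AT}{AT}$. After shrinking, the multiplicity of the eigenvalue $0$ of $A(u)$ is constant. We may also assume that the $A(u)$ are all \emph{elliptic} (possibly zero), all \emph{hyperbolic} or all \emph{parabolic}, as elements of $\mathfrak o(1,n-1)$. We use the same name for the patch.

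\section{Transverse and elliptic patches}\label{s4}

\subsection{Ruling out attracting leaves}

\begin{lemma}\label{attract}
No patch contains a curve transverse to the plaques, fixed pointwise by some $\psi=\varphi^\tau$, along which $D\psi|_{\ell^\perp}$ has spectral radius $<1$.
\end{lemma}

\begin{proof}
Otherwise the basin of a short arc of this curve is an open set $\mathcal B\subset M$. It is the disjoint union of stable manifolds $L_u\simeq\R^{n-1}$, which form a regular sheet. Along the forward orbits of $\psi$, the function $a$ is bounded and $\sigma\to0$. By Lemma~\ref{tube}, $\bar K=0$ on $\mathcal B$. The function $|\Theta|$ is $\psi$-invariant, so it depends only on $u$, and it is positive. Hence $a\gtrsim1$ on $\mathcal B$, and $\mathcal B$ stays away from $\cV$.

The tractor connection is flat along $L_u$. So $L_u$ develops equivariantly into the projectivized isotropic cone of $D^\perp$. The map $\psi$ has an attracting fixed point in $\Sp$. Since $I'$ is an eigenvector with the same eigenvalue as $I$, it spans the repelling fixed point. The part of the cone where $\ip{I'}{T}\neq0$ is a copy of $\R^{n-1}$, which $\psi$ contracts to a point. By equivariance, the development is a diffeomorphism from $L_u$ onto this part.

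Along a path of finite length in $L_u$, the norm $|I|$ is bounded below. So is $|\ip{I'}{T}|=a|I|$. Hence the path converges in $L_u$. Thus $L_u$ is complete and noncompact. It contains plaques of uniform size around each of its points, so its volume is infinite. Since $|du|\lesssim1$, the coarea formula gives $\operatorname{vol}(\mathcal B)=\infty$, which is absurd.
\end{proof}

\subsection{The transverse case}

\begin{proposition}\label{transverse}
There is no transverse patch.
\end{proposition}

\begin{proof}
Let $x$ be a collapsing point in a tube. Choose $t_k$ such that $\lambda_{t_k}(x)\to0$ and $x_k=\varphi^{t_k}x$ converges. Since $X$ is bounded and $du(X)$ is invariant, $a$ is bounded at $x_k$. By \eqref{lower}, $j=0$ and $a\asymp1$ there. So the plaques $Q_k$ of a fixed small radius around $x_k$ lie in $\Omega$, and they are uniformly transverse to $X$.

The translates of $Q_k$ by the flow form a sheet, for which $I'$ is the class of $\X I$. This class is therefore parallel, and $\log|\ip{\X I}{T}|$ has bounded derivative on $Q_k$.

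Let $\psi=\varphi^{t_i-t_k}$. Its conformal factor $\lambda$ at $z$ is the ratio of the values of $\ip{\X I}{T}$ at $\psi z$ and at $z$, where $I$ is transported by $\psi$. So $\lambda\asymp\lambda_{t_i}(x)/\lambda_{t_k}(x)$ as long as $z\in Q_k$ and $\psi z\in Q_i$. Since $\psi$ preserves $X$ and $\ell$, its differential is $O(\lambda)$ on $X^\perp\cap\ell^\perp$ and $O(\lambda^2)$ on $\ell$.

For $i\gg k\gg1$, it follows that $\psi$ contracts $Q_k$ to a tiny set close to $x_k$. This set is tangent to $\ell^\perp$, so it lies in a single translate of $Q_k$. After a small change of time, $\psi$ is a contraction of $Q_k$ into itself. The $X$-orbit of its fixed point contradicts Lemma~\ref{attract}.
\end{proof}

\subsection{The elliptic case}

\begin{proposition}\label{elliptic}
There is no elliptic patch.
\end{proposition}

\begin{proof}
Here $\kappa=0$. In the Jordan decomposition $\X=\X_s+\X_n$, the part $\X_s$ is elliptic with spacelike image, and $\X_n=I\wedge w$ with $w\in E$.

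Let $x$ be a collapsing point in a tube, and take $T_*=(1,\omega)$ in a basis of $E$. Choose $t_k$ such that $\lambda_{t_k}(x)\to0$ and the flags at $x_k=\varphi^{t_k}x$ converge to a flag over a point $p$. We push all data by $\varphi^{t_k}$. Along the orbit, $\X_s$ and $\X_n$ are fixed polynomials in $\X$. So they converge to the Jordan parts of $\X(p)$.

\emph{The field $X$ vanishes at $p$.} At $x_k$ we have $\sigma\to0$ and $|I|\asymp\sigma/a\to0$, by \eqref{lower}. Hence $\X_nT=\pm\ip{w}{T}I\to0$. The vector $\X_sT$ lies in a uniformly spacelike subspace and has square $O(\sigma^2)$. So $X(p)=0$. Also $\X_n(p)\neq0$, since otherwise the flow would be relatively compact and $x$ would not collapse.

\emph{The tensor $W$ does not vanish at $p$.} The auxiliary norm on $E$ at $x_k$ is uniformly equivalent to the norm defined by a unit timelike vector $\mathsf t_k$. We view $\mathsf t_k$ in the fixed space $E$ at $x$, where it has a size $\|\mathsf t_k\|$ and a direction $\omega_k\in\Sp$. Along leaf paths of bounded length from $x_k$, we have $1/\sigma\asymp|\ip{\mathsf t_k}{T_*}|$. In particular $\|\mathsf t_k\|\to\infty$.

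Move $\omega$ from $\delta(x)$ directly away from $\omega_k$, by a fixed small amount, stopping if the antipode is reached. This increases $|\ip{\mathsf t_k}{T_*}|$. So the motion lifts to a path from $x_k$, inside the tube, whose length tends to $0$. At its endpoint $x_k'$ we have $\sigma\asymp1/\|\mathsf t_k\|$. Therefore
\[
|\X_n(x_k)|\lesssim|I|\,\|\mathsf t_k\|\asymp|I|/\sigma(x_k')\asymp1/a(x_k').
\]
So $a(x_k')$ is bounded. By \eqref{lower} this forces $j=0$, and then $\Theta\neq0$ gives $W(p)\neq0$.

\emph{The square of $\X_n(p)$ vanishes.} Since $AT\to0$ at $x_k$, the line $P/D$ is close to a lightlike line of $\ker A$. So the leaf contains a point $z_k$, with $z_k\to p$, at which $X\in\ell$. Consider a sheet through $z_k$, and write $\dot I=\nabla_{\partial_u}I$. At $z_k$ we have $\nabla_{\partial_u}\X\in D\wedge D^\perp$, by \eqref{kill} and \eqref{al}.

Differentiating $\X I=0$ gives $\X\dot I=0$, hence $\ip{w}{I'}=0$. Let $\pi$ be the spectral projection of $\X$ on its generalized kernel, which has constant rank. Then $\X_n=\X\pi$, so
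\[
\pi(\nabla_{\partial_u}\X_n)\pi=\pi(\nabla_{\partial_u}\X)\pi\in D\wedge\cT .
\]
Hence $\dot I\wedge w\in D\wedge\cT$, and $w\in\R I'$ in $E$. Therefore $w$ is isotropic and $\X_n(z_k)^2=0$. Passing to the limit, $\X_n(p)^2=0$.

Since $\X_n(p)T=0$, it follows that $\X_n(p)$ is a nonzero element of $D\wedge T$. It generates $2$-jets with trivial differential, whose conformal factor has gradient in $\ell\setminus\{0\}$. The stabilizer of $(W_p,\nabla W_p)$ in the group of conformal $2$-jets is algebraic and contains $\exp(t\X(p))$. So it contains $\exp(t\X_n(p))$. By \eqref{tidal}, $\Theta$ vanishes at $p$, which contradicts $W(p)\neq0$.
\end{proof}

\section{Completeness of the leaves, and hyperbolic patches}\label{s5}

In this section the patch is hyperbolic or parabolic. The vector field induced by $A$ on $\Sp$ vanishes on a set $\mathcal Z$ with two points or one point, respectively. For each leaf $L$ meeting the patch, put $L^*=\delta^{-1}(\Sp\setminus\mathcal Z)\subset\tilde L$. It is connected and dense in $\tilde L$.

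We normalize $T_*$ by $\ip{AT_*}{AT_*}=1$. Then $\exp(tA)$ is isometric on $\Sp\setminus\mathcal Z$, and $\sigma=\sqrt s\lesssim1$. Shrink the patch so that it lies in a tube over a compact part of $\Sp\setminus\mathcal Z$. By \eqref{lower}, $a\gtrsim1$ on this tube and on its images by the flow.

\subsection{Sliding along the leaves}

\begin{lemma}\label{slide}
The map $\delta:L^*\to\Sp\setminus\mathcal Z$ is a fibration whose fibers are unions of full lines. The leaves stay at a definite distance from $\cV$, and so they are complete. If $C$ is a compact set of regular points over $\Sp\setminus\mathcal Z$, then $a\geq c(C)>0$ on all the lines through $\bigcup_t\varphi^t(C)$.
\end{lemma}

\begin{proof}
Choose a complement to $\cN$ in $\cH$ which is tangent to $\cV$. Since $A$ is bounded, $|T_*|\gtrsim1$. So a path of length $r$ in $\Sp\setminus\mathcal Z$ lifts along this complement to a path of length $\lesssim r$. The lift exists because $\F$ is compact. It changes the distance to $\cV$ by a factor at most $e^{O(r)}$.

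This gives the fibration. It also shows that every line of $L^*$ is obtained by sliding a line of the tube, and therefore misses $\cV$.

Join each $z\in C$ to a point $z'$ of the tube by a path of bounded length over $\Sp\setminus\mathcal Z$. Apply $\exp(tA)$ to its projection, and lift the result from any point of the line through $\varphi^tz$. The lift has bounded length and ends on the line through $\varphi^tz'$. Along it, $|I|$ changes by a bounded factor. So does $\sigma$, because $\sqrt s$ is Lipschitz along leaves and the lift has speed $\lesssim\sqrt s$. Finally, the ratio of the values of $\ip{I'}{T_*}$ at the two ends does not depend on $t$, by \eqref{eigen}. So the values of $a$ at the two ends are comparable.
\end{proof}

\begin{lemma}\label{nocross}
Two of these leaves never cross transversally in $M$ at a point which is, for one of them, regular and over $\Sp\setminus\mathcal Z$. The vector $I'$ is lightlike, and on all the leaves
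\begin{equation}\label{bg}
|I'|\lesssim|\ip{I'}{T}| .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $L_1$ and $L_2$ cross at $z$, and that $z$ is such a point of $L_2$. Transverse intersections persist under perturbation. So we may assume that $L_1$ and $z$ are as in Proposition~\ref{leaves}.

The points $z_k$ lie on the sheet of $L_2$, whose lightlike direction is spanned by a unit vector $l_2$. Put $\lambda=\lambda_{t_k}(z_k)$. Pairing $l_2$ with vectors of $H_k$ gives $\lambda^2\lesssim\lambda\,|D\varphi^{t_k}l_2|$. So, on the sheet of $L_2$,
\[
a(\varphi^{t_k}z_k)\asymp\lambda^2/|D\varphi^{t_k}l_2|\lesssim\lambda\to0 .
\]
This contradicts Lemma~\ref{slide}.

By \eqref{eigen}, $I'$ is lightlike or spacelike. If it is spacelike, the normal displacement $\ip{I'}{T}$ has simple zeros on $L^*$. The neighboring leaves then cross $L$ transversally, along spacelike submanifolds of codimension two. On such a leaf, the singular points and the points over $\mathcal Z$ form a union of lines of positive codimension. This union cannot contain the whole intersection. So we contradict the first assertion.

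Thus $I'$ spans a point $\infty\in\mathcal Z$. Suppose that $\tilde L$ has a point $z$ over $\infty$. Small loops around $\infty$ then lift to loops. So the space of lines of $L^*$, which covers $\Sp\setminus\mathcal Z$, has a single sheet. Let $x\in L$ be in the patch. In one direction of time, $\delta(\varphi^tx)\to\infty$. The lines through $\varphi^tx$ then contain points converging to $z$, and at these points $a\to0$. This is impossible.

Finally, if $|\ip{I'}{T}|/|I'|$ were very small at some point, a short path in the leaf would reach $\infty$. This proves \eqref{bg}.
\end{proof}

So all points of the leaves are regular, and their union is an open set $\cU\subset M$. It is foliated by the leaves provided that they never cross. In that case \eqref{bg} says that the section $\cU\to\F$ has bounded derivative.

\subsection{Holonomy which does not contract}

The next argument belongs to the theory of open saturated sets in codimension one (compare \cite{Di}).

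\begin{lemma}\label{thick}
Assume that the leaves never cross, and that $a\gtrsim1$ on the universal covers of all of them. Then every leaf is relatively compact in $\cU$.
\end{lemma}

\begin{proof}
Fix a timelike line field on $M$, and call its integral arcs \emph{segments}. We may assume that one segment $\tau$ of the patch meets every leaf.

The leaves are complete and the foliation is uniformly Lipschitz. So there is $r>0$ with two properties. First, any segment in $\cU$ of length at most $r$ can be pushed by holonomy along plaques of radius $r$. Second, for $0<\rho\leq r$, the set $C_\rho$ of midpoints of segments of length $\rho$ contained in $\cU$ is relatively compact in $\cU$.

By hypothesis, the holonomy along any path starting from $\tau$ has derivative $\gtrsim1$. The set $C_{r/2}$ is covered by finitely many holonomy images of pieces of $\tau$. So the same bound holds for paths starting from $C_{r/2}$. Reversing the paths, every holonomy from $\tau$ to $C_{r/2}$ has derivative at most some constant $B$.

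Let $x\in\tau$, and take an arc of $\tau$ with endpoint $x$ and length $\epsilon<r/2B$. Push it along any leaf path from $x$. If its length ever reached $r$, its middle half would lie in $C_{r/2}$ and would have length at most $B\epsilon<r/2$. This is absurd. So the arc can be pushed along the whole path, and its length stays $\gtrsim\epsilon$. Doing this on both sides of $x$, we find that the leaf of $x$ lies in some $C_\rho$.
\end{proof}

\subsection{The hyperbolic case}

\begin{proposition}\label{hyperbolic}
There is no hyperbolic patch.
\end{proposition}

\begin{proof}
Write $\mathcal Z=\{o,\infty\}$. The real eigenvalues of $A$ on these two lines are $\mp\kappa\neq0$.

Along a collapsing orbit we have $AT\to0$. So $P/D$ comes arbitrarily close to $\mathcal Z$, and the leaf contains a point over $\mathcal Z$. This point lies over $o$, by \eqref{bg}. After shrinking $J$, every leaf has such a point $z_o$. As in Lemma~\ref{nocross}, for each $z\in L^*$ the lines through $\varphi^tz$ contain points converging to $z_o$, in one direction of time. At these points $a$ is bounded and $\sigma\to0$.

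By Lemma~\ref{tube}, $\bar K=0$ on all the leaves. The function $|\Theta|$ is invariant under the flow and along lines, so it is constant on each $\tilde L$. Hence $\cU\subset\Omega$, the leaves do not cross, and $a\gtrsim1$. By Lemma~\ref{thick}, orbits are relatively compact in $\cU$.

Let $\cT=E_+\oplus E_0\oplus E_-$ be the spectral decomposition of $\X$ for the eigenvalue $\kappa$, the imaginary eigenvalues, and the eigenvalue $-\kappa$. The plane $E_+$ is spanned by $I$ and $\dot I=\nabla_{\partial_u}I$.

Reparametrize $u$ so that $|\Theta|=1$. Then $\pm du$ is well defined on $\cU$. Replacing $I$ by $\mu(u)I$ changes $\ddot I/\mu$ by $2(\mu'/\mu)\dot I$ modulo $D$. So the condition $\ip{\ddot I}{T}=0$ at a point determines the line $\R\dot I$ at this point. We obtain a smooth invariant splitting $E_+=D\oplus D'$ on $\cU$.

Let $x$ be a collapsing point, with $\lambda=\lambda_{t_k}(x)\to0$ and $\varphi^{t_k}x\to p\in\cU$. The map $\varphi^{t_k}_*$ multiplies lengths by $\asymp\lambda$ on $D'$, and by $\asymp\lambda/a\asymp\lambda$ on $D$. It is isometric on the spacelike bundle $E_0$. Since $T(\varphi^{t_k}x)=\lambda\,\varphi_*^{t_k}T(x)$, we get $T(p)\in E_-$.

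So $T(p)$ spans the $\X$-invariant line $E_-\cap D^\perp$, and $X(p)=0$. On the leaf of $p$, the linear part of $X$ has eigenvalues whose real parts are nonzero and of the same sign. This zero therefore persists on the neighboring leaves, in contradiction with Lemma~\ref{attract}.
\end{proof}

\section{The local geometry of parabolic patches}\label{s6}

From now on all patches are parabolic. The aim of this section is the following result.

\begin{theorem}\label{brink}
Every patch contains a smaller one such that, on the universal covers of its leaves, there is a nonzero lightlike conformal vector field $Z$, tangent to $\ell$. It is parallel for a metric $g_1$ of the conformal class, for which $X$ is Killing.
\end{theorem}

\subsection{The slab}

Here $\Sp\setminus\{\infty\}=\R^{n-2}$, and $A$ acts on it as $x\mapsto Rx+y$, with $R$ skew and $0\neq y\in\ker R$. We change the normalization of $T_*$ so that the metric of $\R^{n-2}$ is Euclidean and $|y|=1$. We scale $I$ so that $\ip{I'}{T_*}=1$. Then
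\[
\sigma=\ip{I'}{T},\qquad s=\sigma^2(1+|Rx|^2),\qquad\sigma\lesssim1 .
\]
By Lemmas~\ref{slide} and~\ref{nocross}, the leaves $\tilde L_u$ form a regular sheet $\cS\simeq J\times\R^{n-2}\times\R$. It maps onto the foliated open set $\cU$, and it is a covering on each leaf. The function $\sigma$ is intrinsic, so $g_1=\sigma^{-2}g$ is defined on $\cU$ and is invariant under $X$. By \eqref{bg}, the derivative of $\log\sigma$ along the leaves is bounded.

In the splitting of $g_1$, write $I=(0,l,\beta)$. Then $l=-Z$, where $Z$ is the $g_1$-gradient of $u$. We have $\nabla_{\partial_u}I=(1,\xi,*)$ with $\xi=\nabla^1_{\partial_u}l+\beta\partial_u$. The derivative of this tractor along the leaves lies in $D$. By \eqref{conn}, this gives $\xi\in\ell$, hence $\beta=0$. Since $I'$ is lightlike, it also gives $\mathsf P^1(\ell^\perp)\subset\ell$. Consequently
\[
\nabla^1Z=h\,du\otimes Z
\]
for some function $h$, and the Riemann tensor of $g_1$ has only components of negative weight. In particular $Zh=0$. In coordinates with $Z=\partial_v$,
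\[
g_1=2du\,dv+2du\sum w_i\,dx^i+H\,du^2+|dx|^2,
\]
where the $w_i$ do not depend on $v$ and $H$ is affine in $v$. So, in parallel frames along a line, all covariant derivatives of the curvature of $g_1$ are polynomial in $v$.

The line bundle $\ell$ has curvature $dh\wedge du$. To prove Theorem~\ref{brink}, it suffices to show that $h$ depends only on $u$, for then $Z$ is parallel after a change of the parameter $u$.

\subsection{Recurrence of the lines}

Let $\Psi_j$ be the first of $\Psi_1,\Psi_2,\Psi_0$ which does not vanish identically on $\cS$. It is a function of $(u,x)$.

The plane spanned by $I$ and $I'$ is parallel along leaves, and by \eqref{bg} it is uniformly far from being orthogonal to $T$. So on a plaque of fixed size around a point $z$, all leafwise derivatives of $\log\sigma$ and $\log a$ are bounded. The functions $\sigma(z)(x-x(z))$ have bounded derivatives of all orders, and uniformly independent differentials. We may therefore differentiate \eqref{psi}:
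\begin{equation}\label{psir}
|\partial_x^r\Psi_1|\lesssim a\sigma^{1+r},\qquad|\partial_x^r\Psi_2|\lesssim a\sigma^{2+r},\qquad|\partial_x^r\Psi_0|\lesssim a^2\sigma^r .
\end{equation}

\begin{lemma}\label{nonpoly}
The tensor $\partial_x^{2n}\Psi_j$ does not vanish identically.
\end{lemma}

\begin{proof}
Otherwise the last nonzero derivative of $\Psi_j$ depends only on $u$. After shrinking $J$, \eqref{psir} and $\sigma\lesssim1$ give $a\gtrsim1$ on all of $\cS$. By Lemma~\ref{thick}, orbits are relatively compact in $\cU\subset\{s>0\}$. Since $s\circ\varphi^t=\lambda_t^2s$, no point of the patch collapses. This contradicts (H).
\end{proof}

Shrink $J$ so that $\partial_x^{2n}\Psi_j$ is bounded away from zero on a set $J\times B$. On the lines over this set, \eqref{psir} gives $a\sigma^{n-2}\gtrsim1$. The auxiliary volume element is comparable to $a\sigma^{n-2}\,du\,dx$ times arc length along the lines, and the lines have infinite length. So the lines over any open subset of $J\times B$ form a set of infinite volume. Its projection to $M$ therefore has unbounded multiplicity.

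Two points of $\cS$ with the same projection determine a germ of $g_1$-isometry $\gamma$. It extends along the whole leaf, where it has no fixed point. It induces an isometry of $\R^{n-2}$, and it acts affinely on the lines. Among many points with the same projection, two give nearly the same frame of $\R^{n-2}$. We conclude:
\begin{quote}
$(*)$ For each $u_0\in J$ there are such germs $\gamma_k$, between leaves whose parameters tend to $u_0$, such that the induced isometries of $\R^{n-2}$ tend to the identity.
\end{quote}

\subsection{Proof of Theorem~\ref{brink}}

We use the integrability theorem \cite{Gr,P2}, in the form of \cite[Theorem 3.1]{F4}. Let $\mathcal K$ be the equivariant map, on the orthonormal frames of $g_1$, formed by the curvature and its derivatives up to a sufficiently high order. Over a dense open set, every vector in the kernel of $D\mathcal K$ is the value of the lift of a local Killing field, and the local Killing algebra is locally constant.

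Suppose that $\partial_xh\neq0$ on an open set $O\subset\cS$. We take $O$ small, inside this dense set, and injecting in $M$. Local isometries of $O$ preserve $\ell$ and $dh\wedge du$. Since $\partial_xh$ is constant along lines, a Killing field which is tangent to a line acts on it by translations of $v$.

\emph{Step 1: $Z$ is tangent to the Killing orbits at a dense set of points.}
Shrink $O$ so that the Zariski closure of the image of $\mathcal K$ is minimal. By Rosenlicht's theorem \cite{Ro}, on a dense Zariski open subset of this closure, the tangent spaces to the $\OO(1,n-1)$-orbits are cut out by the differentials of invariant rational functions. So if the claim fails, there is such a function whose composition $\iota$ with $\mathcal K$ is nonconstant on some lines.

On the line over $(u,x)$, it is a rational function $\iota_{u,x}(v)$. Near a suitable $(u_0,x_0)$, its degree is constant and positive. It then depends continuously on $(u,x)$, as a map of the Riemann sphere. Property $(*)$ gives identities
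\[
\iota_{u_k',x_k'}(\alpha_kv+\beta_k)=\iota_{u_k,x_0}(v),
\]
where both base points tend to $(u_0,x_0)$. The invariance of $dh\wedge du$ shows that $|\alpha_k|\to1$. By choosing the two points in $(*)$ with the same orientation of $Z$, we get $\alpha_k\to1$.

A nonconstant rational function has a limit at infinity and has no period. Hence $\beta_k\to0$. So $\gamma_k$ maps a point of $O$ to another point of $O$. This contradicts the injectivity of $O\to M$.

\emph{Step 2: Killing fields proportional to $Z$ on a plaque.}
Let $Y$ be a Killing field with $Y(z)=Z(z)$. Then $Y=Z$ on the line of $z$, and $N=\nabla^1Y$ is parallel along it. In a parallel frame, $\mathcal K(v)$ solves the linear equation $\mathcal K'=\pm N\cdot\mathcal K$. Since $\mathcal K(v)$ is polynomial, it is annihilated by the semisimple part of $N$. So we may replace $N$ by its nilpotent part, which acts trivially on $\ell^\perp/\ell$.

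The integrability theorem gives a Killing field with this new $1$-jet. It induces on $\R^{n-2}$ a Killing field whose $1$-jet vanishes at a point. So it is proportional to $Z$ on the plaque of $z$.

Let $\kk_u$ be the space of Killing fields of $O$ which are proportional to $Z$ on the plaque $u$. We have shown that $\kk_u\neq0$ for a dense set of $u$, and hence for all $u$. Shrink $O$ so that $\dim\kk_u$ is constant.

A Killing field $Y$ induces a vector field $\xi(u)\partial_u$. If $Y\in\kk_{u_0}$, then $\xi(u_0)=\xi'(u_0)=0$, because $Y$ acts on the lines by translations. The Lie derivative of $\nabla^1du=h\,du^2$ gives $\xi''=Yh+\xi'h$, so $\xi''(u_0)=0$ too. After shrinking, the algebra of the fields $\xi\partial_u$ is zero or transitive. By Lie's classification of transitive finite-dimensional algebras on the line, $\xi\equiv0$. So each $\kk_u$ is contained in the algebra $\kk$ of Killing fields which preserve $u$, and is an ideal of $\kk$.

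\emph{Step 3: a Heisenberg commutator.}
Each $\kk_u$ is abelian, because its brackets vanish on a hypersurface. So the sum $\mathfrak n$ of these ideals is nilpotent. A nilpotent algebra of Euclidean Killing fields is abelian. Hence $[\mathfrak n,\mathfrak n]\subset\bigcap_u\kk_u$.

Suppose that $\mathfrak n$ is abelian. Take a smooth family $Y_u\in\kk_u$, with $Y_u=fZ$ on the plaque $u$. The $(\partial_u,\partial_{x^i})$ component of the Killing equation shows that $\dot Y_u=dY_u/du$ induces the field $\partial_xf$ on this plaque. Hence $[\dot Y_u,Y_u]=|\partial_xf|^2Z$ there. So $\partial_xf=0$, that is, $\dot Y_u\in\kk_u$. This means that $\kk_u$ is independent of $u$.

In both cases there is a nonzero Killing field of the form $fZ$ on $O$. Its Killing equation reads $df=-fh\,du$. So $h$ depends only on $u$ where $f\neq0$. This contradiction proves the theorem. \qed

\section{The global argument}\label{s7}

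\subsection{A differential inequality}

Let $c(r)$ be an affinely parametrized lightlike geodesic of $g$, and consider $s$ as a function of $r$.

\begin{proposition}\label{ode}
Along every lightlike geodesic of $M$ with bounded velocity,
\[
|s'''|\lesssim|s|+|s'|+|s''| .
\]
\end{proposition}

\begin{proof}
By continuity it is enough to check this, with a uniform constant, for a dense set of lightlike vectors.

On a conformally flat open set, $\X$ is parallel. By \eqref{conn}, $\X T$ satisfies $(\X T)''=-q\,\X T$, where $q=\mathsf P(c',c')$. Since $s=\ip{\X T}{\X T}$, we get $s'''=-4qs'-2q's$.

The patches given by Theorem~\ref{brink} are dense in $\Omega$. On such a patch, assume that $c'\notin\ell$. The products $g(X,c')$ and $g(Z,c')$ are constant, and the second is nonzero. So there is a constant $k$ such that $X-kZ\perp c'$. This field is conformal, so its class $\mathcal J$ in $c'^\perp/c'$ is a Jacobi field. Moreover $s=|\mathcal J|^2$, because $g(X,Z)=g(Z,Z)=0$.

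Now $|\mathcal J''|\lesssim|\mathcal J|$ and $|\mathcal J'''|\lesssim|\mathcal J|+|\mathcal J'|$. Hence
\[
s''=2|\mathcal J'|^2+O(s),\qquad|s'''|\lesssim|\mathcal J|^2+|\mathcal J'|^2\lesssim s+|s''| .\qedhere
\]
\end{proof}

\subsection{An invariant plane}

Fix a patch as in Theorem~\ref{brink}, a collapsing point $x$ in it, and its leaf in $\cS$. Let $\mathcal P$ be the union of the lines of this leaf which lie over the axis $\R y\subset\R^{n-2}$. It is a surface tangent to $X$ and $Z$.

By Lemma~\ref{slide}, $a\gtrsim1$ on $\mathcal P$. The orbit of $x$ stays at bounded distance from the axis in $\R^{n-2}$, and $\inf\sigma=0$ on this orbit. Sliding to $\mathcal P$ changes $\sigma$ by a bounded factor. So
\begin{equation}\label{plane}
\inf_{\mathcal P}a>0,\qquad\inf_{\mathcal P}\sigma=0 .
\end{equation}
We shall show that these two properties are incompatible.

Let $\nu$ be the lightlike vector with $du(\nu)=1$ which lies in the plane spanned by $\ell$ and a fixed timelike line field. Then $|\nu|\asymp a$. Put
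\[
\Upsilon=d\log\sigma,\qquad b=\Upsilon(\nu),\qquad f=g_1(X,\nu).
\]
Recall that $\Upsilon$ is bounded on $\ell^\perp$, and that
\begin{equation}\label{lc}
\nabla_vw=\nabla^1_vw+\Upsilon(v)w+\Upsilon(w)v-g(v,w)\Upsilon^\sharp .
\end{equation}

\begin{lemma}\label{energy}
The function $\cE=\sigma(1+|b|/a)$ is bounded below on $\mathcal P$ by a positive constant.
\end{lemma}

\begin{proof}
Let $z\in\mathcal P$. We first choose a lightlike geodesic through $z$ along which $s$ is small.

The vector $\nabla^1_\nu X$ lies in $\ell^\perp$. Split its class in $\ell^\perp/\ell$ along $\operatorname{im}R\oplus\ker R$. The first component has length $\lesssim a$. Indeed, by \eqref{lc}, it is controlled by $\nabla X$ and by $\Upsilon|_{\ell^\perp}$, since the class of $X$ lies in $\ker R$. Adding to $\nu$ a vector $v\in\ell^\perp$ changes this component by $Rv$. So we can cancel it by replacing $\nu$ with a lightlike vector $\nu_1$ such that $\nu_1-\nu\in\ell^\perp$ has length $\lesssim a$.

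The second component does not depend on the choice of $\nu$. It is invariant under the flows of $X$ and $Z$, so its $g_1$-norm is constant on $\mathcal P$.

Let $c_z$ be the geodesic with initial velocity $\nu_1/a$. For the Jacobi field $\mathcal J$ in the proof of Proposition~\ref{ode}, formula \eqref{lc} gives
\[
|\mathcal J(0)|=\sigma,\qquad|\mathcal J'(0)|\lesssim\sigma(|b|+a+1)/a\lesssim\cE(z).
\]
So $s$, $s'$ and $s''$ are $O(\cE(z)^2)$ at $r=0$. By Proposition~\ref{ode} and Gronwall's lemma, $|s|\lesssim\cE(z)^2$ on an arc of $c_z$ of uniform size. This holds whether or not the arc stays in $\cU$.

Suppose now that $\cE(z_k)\to0$. Along a subsequence, the plaques of a fixed radius around $z_k$ converge. So do the geodesics $c_{z_k}$, and the two limits are transverse. Fix a large index $i$. Then $c_{z_k}$ meets the plaque of $z_i$ for all large $k$. On this plaque, $s\geq\sigma^2$ is bounded below by a positive constant. This contradicts $|s|\lesssim\cE(z_k)^2\to0$.
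\end{proof}

\subsection{The contradiction}

The vector field $\xi=X-fZ$ is tangent to $\mathcal P$ and orthogonal to $\nu$, and $|\xi|\asymp\sigma$. It is complete on $\mathcal P$, because the leaf is complete.

\begin{lemma}\label{system}
On $\mathcal P$,
\[
|\xi\log\sigma|\lesssim\sigma,\qquad|f|\lesssim a/\sigma^2,\qquad|\xi f+b|\lesssim a,\qquad|\xi b|\lesssim a\sigma .
\]
\end{lemma}

\begin{proof}
The first bound holds because $\Upsilon$ is bounded on $\ell^\perp$. The second holds because $\sigma^2f=g(X,\nu)$ and $X$ is bounded.

By \eqref{bg}, the derivative of $\nu$ along the leaves is $O(a)$. Put $w=\nabla_\xi\nu-\Upsilon(\xi)\nu$, so that $|w|\lesssim a\sigma$. By \eqref{lc}, $\nabla^1_\xi\nu=w-b\xi$. Since $du$ is $g_1$-parallel, $w\in\ell^\perp$.

Along $\mathcal P$, the field $X$ is $g_1$-parallel. Indeed, it commutes with the parallel field $Z$, and its square $1+|Rx|^2$ is minimal on $\mathcal P$. So $\xi f=g_1(X,w)-b=-b+O(a)$.

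The transformation law of the Schouten tensor gives
\[
(\nabla_\xi\Upsilon)(\nu)=(\mathsf P^1-\mathsf P)(\xi,\nu)-\Upsilon(\xi)b .
\]
Hence $\xi b=(\mathsf P^1-\mathsf P)(\xi,\nu)+\Upsilon(w)$. The curvature of $g_1$ annihilates $Z$, and $\mathsf P^1Z=0$. Therefore $\mathsf P^1(\xi,\nu)=\pm du(W(\xi,\nu)\nu)$. All three terms are thus $O(a\sigma)$.
\end{proof}

By Lemma~\ref{energy}, there is $\epsilon_1>0$ such that
\begin{equation}\label{small}
a\lesssim\sigma|b|\qquad\text{wherever }\sigma\leq\epsilon_1 .
\end{equation}
At such points, Lemma~\ref{system} gives
\[
|f|\lesssim|b|/\sigma,\qquad\xi f=-b\,(1+O(\sigma)),\qquad|\xi\log|b||\lesssim\sigma^2 .
\]

By \eqref{plane}, we can start from a point of $\mathcal P$ where $\sigma=\epsilon$ is as small as we like. Let $b_0\neq0$ be the value of $b$ there. Follow $\pm\xi$, with parameter $r\geq0$, in the direction in which $|f|$ increases. We may assume $\epsilon_1$ so small that $|\xi f+b|\leq|b|/2$ when $\sigma\leq\epsilon_1$.

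As long as $\sigma\leq\epsilon_1$ and $\tfrac12\leq b/b_0\leq2$, we have $|f|\geq|b_0|r/4$. Hence $\sigma\lesssim1/r$. Since $1/\sigma$ has bounded derivative in $r$, we also have $\sigma\leq2\epsilon$ up to a time comparable to $1/\epsilon$. Thus
\[
\sigma\lesssim\min(\epsilon,1/r),\qquad|\log(b/b_0)|\lesssim\int_0^\infty\min(\epsilon,1/r)^2\,dr=2\epsilon .
\]
For $\epsilon$ small enough, these bounds improve the two conditions we assumed. So the conditions hold for all $r\geq0$.

Then \eqref{small} gives $a\lesssim|b_0|/r\to0$, which contradicts \eqref{plane}. Hypothesis (H) is therefore impossible.

\section{Conclusions}\label{s8}

\subsection{Proof of Theorems~\ref{A} and~\ref{B}}

Assume that $(M,g)$ is not conformally flat. Then $\Omega\neq\emptyset$, because $n\geq4$. Put $\Lambda=\inf_t\lambda_t$. This function takes values in $[0,1]$ and is upper semicontinuous.

Since (H) fails, $\Lambda>0$ on a nonempty open subset of $\Omega$. By Baire's theorem, one of the closed sets $\{\Lambda\geq1/k\}$ contains a nonempty open set $U\subset\Omega$. This is Theorem~\ref{B}.

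The cocycle relation gives $\Lambda\circ\varphi^t=\Lambda/\lambda_t$. So $\Lambda^n\operatorname{vol}_g$ is a finite invariant measure, and its density is positive on $U$. This proves Theorem~\ref{A}.

\subsection{Proof of the corollaries}

By Poincar\'e recurrence, $U$ contains no wandering point. This gives the first part of Corollary~\ref{C}. The second follows from Theorem~\ref{A}, because a closed simply connected Lorentz manifold is never conformally flat \cite[Proposition B]{MP}.

For Corollary~\ref{D}, choose $X$ so that its flow is a closed noncompact subgroup. By the theorems of Lusin and Poincar\'e, for almost every $x\in U$ there are $t_k\to\infty$ such that $\varphi^{t_k}x\to x$ and $\Lambda(\varphi^{t_k}x)\to\Lambda(x)$. Hence $\lambda_{t_k}(x)\to1$.

Suppose that the differentials $D_x\varphi^{t_k}$ were bounded. Since $W_x\neq0$, the operator $W_x(\cdot,\nu)\nu$ on $\nu^\perp/\nu$ is nonzero for an open set of lightlike vectors $\nu$. By \eqref{tidal}, the $2$-jets of $\varphi^{t_k}$ at $x$ would be bounded too. This contradicts properness.

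We thus get an unbounded sequence $B_k\in\OO(T_xM)$ with $B_k\cdot W_x\to W_x$. Orbits of algebraic actions are locally closed, so the stabilizer of $W_x$ is noncompact. Equivalently, $W_x$ is annihilated by a nonzero element of $\mathfrak o(T_xM)$ with real spectrum. This is a closed condition, so it holds on all of $U$. In dimension four, it characterizes the types $D$ and $N$ among nonzero Weyl tensors.

\end{document}
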